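# Maximum Clique in Disk Graphs in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic $n^{O(\log n)}$-time algorithm for Maximum Clique in disk graphs. The best previous bound was $2^{\tilde O(n^{2/3})}$. Thus the problem, whose complexity has been open since 1990, is not NP-hard unless all of NP can be solved in quasi-polynomial time. The algorithm needs no geometric representation. It also applies to unit ball graphs in $\mathbb R^3$ and to all pseudo-disk graphs, including intersection graphs of homothets of any convex polygon. In the other direction, the weighted problem has no polynomial-time algorithm on disk graphs or on unit ball graphs unless FPT = W[1].

## 1. Introduction

### Previous results

Clark, Colbourn and Johnson [2] solved Maximum Clique on unit disk graphs in polynomial time. Brimkov et al. [1] allowed scaling, but for polygons. For homothets of a convex polygon with $k$ side directions, they proved that there are at most $n^k$ maximal cliques and obtained an $O(n^{k+3})$-time algorithm. This gives nothing as the polygon approaches a disk. Whether Maximum Clique is NP-hard on disk graphs is the main open question of the area [4, 6, 7].

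The strongest results so far are the following.

- Bonamy et al. [3] gave an exact $2^{\tilde O(n^{2/3})}$-time algorithm and a randomized efficient approximation scheme, both for disk graphs and for unit ball graphs in $\mathbb R^3$.
- Bonnet, Grelier and Miltzow [4] extended these results to homothets of a centrally symmetric convex set.
- Keil and Mondal [6] gave an $n^{2k+O(1)}$-time algorithm for disks with $k$ distinct radii.

Let $\mathcal O$ be the class of graphs with no induced subgraph that is a disjoint union of two odd cycles. Complements of disk graphs and of unit ball graphs in $\mathbb R^3$ belong to $\mathcal O$ [3]. Approximation schemes for independent sets in this class appear in [3, 8], but it was not known whether the exact problem is NP-hard there [4]. Grelier [5] conjectured that complements of convex pseudo-disk graphs belong to $\mathcal O$.

### New results

**Theorem 1.** Let $G\in\mathcal O$ have $n$ vertices and positive integer weights of total at most $W$, where $W\ge2$. A maximum weight independent set of $G$ can be found deterministically in time $(n+\log W)^{O(\log W)}$.

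As in [1], a family of *pseudo-disks* is a family of closed Jordan regions in which $A\setminus B$ is path-connected or empty for all members $A,B$. Intersection graphs of homothets of a convex polygon are pseudo-disk graphs [1, Lemma 2]. We prove Grelier's conjecture without assuming convexity.

**Theorem 2.** The complement of every pseudo-disk graph belongs to $\mathcal O$.

**Corollary.** Maximum Clique can be solved in time $n^{O(\log n)}$, given only the graph, on disk graphs, pseudo-disk graphs, and unit ball graphs in $\mathbb R^3$. It is not NP-hard on any of these classes unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

For the homothetic polygons of [1], this bound is independent of the polygon.

Our last result shows that the weighted problem is unlikely to be polynomial.

**Theorem 3.** Given an $N$-vertex graph $H$ and an integer $k$, one can construct in time $2^{O(k)}N^{O(1)}$ an integer $T$ and a family of $n$ disks, with rational centers and radii and positive integer weights of $O(\log^2n)$ bits, such that $H$ has a $k$-clique if and only if some pairwise intersecting subfamily has weight at least $T$. The same holds for unit balls in $\mathbb R^3$.

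So with weights of $O(\log^2 n)$ bits, Maximum Weight Clique on disk graphs is solvable in quasi-polynomial time, but not in polynomial time unless FPT = W[1]. We do not settle whether the unweighted problem is in P. The constant in the exponent of Theorem 1 is large, and we have not optimized it.

### Method

To find an independent set of weight $T$, we measure progress by the gap between the fractional optimum and $T$. There are two main steps.

1. Every fractional independent set can either be rounded with no loss, or it singles out a constant number of vertex sets that together cover an odd closed walk. For each of these sets, the fractional point violates an inequality valid for all solutions not containing the set.
2. Unless a solution can be found directly, committing to one of these sets reduces the gap by a constant factor.

A recursive call on that set therefore either finds a solution or justifies a cutting plane. The ellipsoid method needs polynomially many such calls, and the recursion has logarithmic depth.

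The gap is a standard measure in parameterized algorithms [11]. The round-or-cut method goes back to [12], and nested ellipsoid computations were used in [13].

## 2. Preliminaries

We write $N[S]$ for the closed neighborhood of $S$. The class $\mathcal O$ is hereditary. The vertex set of an odd closed walk contains an induced odd cycle, so

$$G\in\mathcal O,\ C\text{ an odd closed walk}\quad\Longrightarrow\quad G-N[C]\text{ is bipartite.}\tag{1}$$

For $G=(V,E)$ with weights $w$, let
$$\mathrm{FRAC}(G)=\{x\in[0,1]^V:\ x_u+x_v\le1\text{ for all }uv\in E\},$$
and let $\mathrm{LP}(G)$ be the maximum of $w\cdot x$ over this polytope. We use three standard facts.

**(F1)** If $G$ is bipartite, an independent set of weight $\mathrm{LP}(G)$ can be found in polynomial time.

**(F2)** (Nemhauser and Trotter [9].) An optimal $x\in\{0,\frac12,1\}^V$ can be found in polynomial time. For any such $x$, some maximum weight independent set contains every vertex of value $1$ and no vertex of value $0$.

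**(F3)** (Grötschel, Lovász and Schrijver [10, Theorem 6.4.1].) Let $P$ be the convex hull of a possibly empty subset of $\{0,1\}^n$, given by a separation oracle whose answers have at most $b$ bits. One can find a point of $P$, or conclude that $P$ is empty, in oracle time polynomial in $n$ and $b$.

If $x\in\mathrm{FRAC}(G)$, all neighbors of a vertex of value $1$ have value $0$. Applying (F1) to the fractional vertices gives:

**(F4)** If the vertices with $0<x_v<1$ induce a bipartite graph, an independent set of weight at least $w\cdot x$ can be found in polynomial time.

For $x\in\mathrm{FRAC}(G)$, the *slack* of an edge is $s_x(uv)=1-x_u-x_v$. The slack $s_x(Q)$ of a walk is the sum over its edges. Sums over walks count repetitions.

Let $Q=(v_0,\dots,v_{2l})$ be a walk of even length, where $l\ge0$. Its *core* is $S(Q)=\{v_0,v_2,\dots,v_{2l}\}$, and its *walk inequality* is
$$\sum_{i=0}^{2l}x_{v_i}\le l.\tag{2}$$

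The incidence vector of an independent set $I$ satisfies (2) whenever $S(Q)\not\subseteq I$. Indeed, remove an even position whose vertex is not in $I$. The remaining positions pair up into $l$ edges.

We call $Q$ *overloaded* if $x$ violates (2). Since $s_x(Q)=2l-2\sum_i x_{v_i}+x_{v_0}+x_{v_{2l}}$, this is equivalent to
$$s_x(Q)<x_{v_0}+x_{v_{2l}}.\tag{3}$$

## 3. Rounding without loss

**Proposition 4.** There are an absolute constant $K$ and a polynomial-time algorithm that, given $G\in\mathcal O$, weights $w$, and a rational $x\in\mathrm{FRAC}(G)$, returns one of the following:

**(a)** an independent set of weight at least $w\cdot x$;

**(b)** at most $2K$ overloaded walks, each of length at most $2n$, whose cores together cover an odd closed walk.

Fix the constants
$$c=\tfrac1{32},\qquad \lambda=(c/2)^3,\qquad r=\frac{2}{c\lambda}+9,\qquad K=8r+12.$$
We may assume $0<x_v<1$ for all $v$: delete the integral vertices, and in outcome (a) add back those of value $1$. By (F1), we may assume that $G$ is not bipartite.

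### 3.1 Links

Put $\mu_x(v)=\min(x_v,1-x_v)$. The function $t\mapsto\min(t,1-t)$ is 1-Lipschitz and symmetric about $\frac12$. Hence $|\mu_x(u)-\mu_x(v)|\le s_x(uv)$ on every edge. It follows that the condition
$$s_x(Q)<\mu_x(u)+\mu_x(v),\qquad\text{where }u,v\text{ are the ends of }Q,\tag{4}$$
passes from a walk to all its subwalks. This observation holds for every point of $\mathrm{FRAC}(G)$.

A *link* is a walk that is a single edge or satisfies (4). Links are always defined with respect to the input point $x$. Subwalks of links are links. The *link distance* between two vertices is the least number of links whose concatenation joins them.

By (3), every link of even length is overloaded. So the vertices of any link are covered by the cores of at most two overloaded walks: take the longest even subwalks starting at its first and second vertices.

For each pair of vertices and each parity, a shortest path computation in the bipartite double cover finds a link with those ends and that parity, if one exists. Such a link has length at most $2n$. Breadth-first search then finds an odd closed walk $C$ made of the smallest possible number $k$ of links.

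If $k\le K$, we have outcome (b). **From now on assume $k>K$.** We will obtain outcome (a).

The next lemma adapts the analysis of a shortest odd cycle in [3] to link distance.

**Lemma 5.** We can find sets $A_1,A_2,A_3$ covering $V$ such that, for each $j$, the set $U_j$ of vertices at link distance at most $r$ from $A_j$ induces a bipartite graph.

*Proof.* Call the ends of the $k$ links of $C$ its *nodes*. Split $C$ into two walks $P_1,P_2$ of at most $\lceil k/2\rceil$ links each. For $j=1,2$, let $A_j$ consist of the vertices at link distance at most $r+2$ from a node of $P_j$. Let $A_3=V\setminus(A_1\cup A_2)$.

Every vertex of $N[C]$ is at link distance at most $2$ from a node. So $U_3$ avoids $N[C]$, and $G[U_3]$ is bipartite by (1).

For $j=1,2$, join each $v\in U_j$ to a node of $P_j$ by at most $2r+2$ links. Color $v$ by the parity of the walk that follows $P_j$ from its start to this node and then continues to $v$. Suppose an edge is monochromatic. This edge, the two joining walks, and a portion of $P_j$ form an odd closed walk with at most
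$$1+2(2r+2)+\lceil k/2\rceil<k$$
links, a contradiction. ∎

Call $v$ *central* if $\mu_x(v)>c$.

**Lemma 6.** Suppose $s_x(Q)\le1/\lambda$, and every subwalk of $Q$ without central vertices is a link. Then $Q$ is a concatenation of fewer than $r$ links.

*Proof.* We may assume that $Q$ has a central vertex. The portions up to the first central position and from the last one each need at most two links. The portion between two consecutive central positions needs at most three.

Start at the first central position and proceed in rounds. In each round, advance to the furthest central position reachable with slack at most $2c$. This portion is one link. Then advance to the next central position, if there is one.

A round uses at most four links, and every round but the last uses more than $2c$ slack. The total number of links is therefore at most $4+4\bigl(1+1/(2c\lambda)\bigr)<r$. ∎

### 3.2 Moving close to an integral point

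**Lemma 7.** We can find $x^*\in\mathrm{FRAC}(G)$ such that:

1. $w\cdot x^*\ge w\cdot x$;
2. $x^*_v=x_v$ for every noncentral $v$;
3. $s_{x^*}(e)\ge\lambda s_x(e)$ for every edge $e$;
4. $\mu_{x^*}(v)\le\frac18$ for every $v$.

*Proof.* We construct $x^0=x,x^1,x^2,x^3=x^*$. We maintain properties 1 and 2, together with $s_{x^j}\ge(c/2)^js_x$.

At stage $j$, write $y=x^{j-1}$ and $\delta=jc$. Call $v$ *active* if $\mu_y(v)>\delta$. By property 2, active vertices are central.

Let $D$ be the shortest path distance with edge lengths $s_x$, using only edges that have a central end. Define
$$\psi_v=\max\{0,\ 1-c-\lambda D(A_j,v)\}.$$
In a walk along such edges, a subwalk without central vertices is a single vertex. Lemma 6 therefore shows that $\psi$ vanishes outside $U_j$.

Fix a bipartition of $G[U_j]$, and choose $\theta$ uniformly in $(\delta,1-\delta)$. Give the first side threshold $\theta$ and the second side threshold $1-\theta$. For active $v\in U_j$, put $\hat y_v=1-\delta$ if $y_v$ exceeds its threshold, and $\hat y_v=\delta$ otherwise. For all other $v$, put $\hat y_v=y_v$. Then $\mathbb E\hat y=y$.

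The point $\hat y$ satisfies the edge inequalities inside $U_j$. Indeed, two adjacent active vertices cannot both exceed their thresholds. Also, an inactive neighbor of an active vertex has value less than $1-\delta$, and hence at most $\delta$.

Set
$$x^j_v=y_v+\psi_v(\hat y_v-y_v).$$
There are $O(n)$ possible outcomes, and their mean is $y$. Choose one with $w\cdot x^j\ge w\cdot y$. Only active vertices change.

An edge with no active end keeps its slack. Any other edge $uv$ has a central end, so $|\psi_u-\psi_v|\le\lambda s_x(uv)$. Let $a=\min(\psi_u,\psi_v)\le1-c$. If $a>0$, both ends lie in $U_j$. Thus $a\,s_{\hat y}(uv)\ge0$ in every case, and
$$
\begin{aligned}
s_{x^j}(uv)&\ge(1-a)s_y(uv)+a\,s_{\hat y}(uv)-|\psi_u-\psi_v|\\
&\ge\bigl(c(c/2)^{j-1}-\lambda\bigr)s_x(uv)\ \ge\ (c/2)^js_x(uv).
\end{aligned}
$$
In particular, $x^j\in\mathrm{FRAC}(G)$.

Finally, $\psi=1-c$ on $A_j$. Hence every $v\in A_j$ has $\mu_{x^j}(v)\le(j+1)c$ and is inactive at all later stages. The sets $A_j$ cover $V$ and $4c=\frac18$, which proves property 4. ∎

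### 3.3 Decomposing the remainder

Let $z=\mu_{x^*}$ and $F=\{v:x^*_v\ge\frac78\}$. The set $F$ is independent. An *$F$-edge* is an edge $uv$ with $u\notin F$ and $v\in F$. On such an edge,
$$z_v-z_u=s_{x^*}(uv)\ge0.$$

Call a vector $y\ge0$ *monotone* if $y_u\le y_v$ on every such edge. Define the affine map
$$\Phi(y)_v=\begin{cases}1-y_v&v\in F,\\ y_v&v\notin F.\end{cases}$$
Then $\Phi(z)=x^*$. If $y$ is monotone and $y\le\frac12$, then $\Phi(y)\in\mathrm{FRAC}(G)$, and $\Phi(y)$ is integral wherever $y$ vanishes. We will write $z$ as a convex combination of such vectors, each supported in one of the sets $U_j$.

Let $\Delta$ be the shortest path distance along $F$-edges, with lengths $s_{x^*}$. Define
$$\rho_j(v)=\max\Bigl\{-z_v,\ \max_{t\notin U_j}\bigl(z_t-\Delta(t,v)\bigr)\Bigr\},\qquad e_j=\frac{z+\rho_j}2,\qquad d_j=\frac{z-\rho_j}2.$$
Both $z$ and $\rho_j$ are 1-Lipschitz for $\Delta$. Moreover $|\rho_j|\le z$, and $\rho_j=z$ outside $U_j$. Hence $e_j$ and $d_j$ are monotone, $e_j+d_j=z$, and $d_j$ vanishes outside $U_j$.

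**Claim.** The vector $e_j$ vanishes on $N[A_j]$.

*Proof.* If $e_j(v)>0$, there is a walk $Q$ from some $t\notin U_j$ to $v$ with
$$s_{x^*}(Q)<z_t+z_v\le\tfrac14.$$
Property 3 gives $s_x(Q)\le1/\lambda$. The walk $Q$ satisfies (4) for $x^*$, and so do all its subwalks. By property 2, those without central vertices are links. Lemma 6 shows that $t$ and $v$ are at link distance less than $r$. If $v\in N[A_j]$, this gives $t\in U_j$, a contradiction. ∎

For $\{i,j,l\}=\{1,2,3\}$, define coordinatewise
$$p_i=d_i+(e_j+e_l-z)^+,\qquad q_{ij}=\min(d_i,e_j)=e_j-(e_i+e_j-z)^+,$$
where $a^+=\max(a,0)$. Clearly $q_{ij}$ is monotone and supported in $U_i$.

The same is true of $p_i$. By the Claim, on every edge one of $e_1,e_2,e_3$ vanishes at both ends.

- If $e_i$ does, then $p_i=\max(z,e_j+e_l)$ at both ends.
- If $e_j$ or $e_l$ does, then $p_i=d_i$ at both ends.

Both expressions are monotone. A vertex outside $U_i$ lies in $A_j\cup A_l$, so there $p_i=d_i=0$.

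Adding the definitions gives $2\sum_ip_i+\sum_{i\ne j}q_{ij}=6z$, where the second sum has six terms. Hence
$$x^*=\frac16\sum_i\Phi(2p_i)+\frac1{12}\sum_{i\ne j}\Phi(2q_{ij})$$
is a convex combination. Each of the nine vectors $2p_i$, $2q_{ij}$ is at most $4z\le\frac12$. So all nine points lie in $\mathrm{FRAC}(G)$, and each is integral outside a set that induces a bipartite graph.

One of these points has weight at least $w\cdot x^*\ge w\cdot x$. Applying (F4) to it gives outcome (a). All steps use polynomially many operations on rationals of polynomial size. This proves Proposition 4. ∎

## 4. The algorithm

For an independent set $S$, define
$$\mathrm{loss}(S)=\mathrm{LP}(G)-w(S)-\mathrm{LP}(G-N[S])\ \ge0.$$

**Lemma 8.** Let $G\in\mathcal O$ satisfy $\mathrm{LP}(G)=w(V)/2$. Given independent sets $S_1,\dots,S_t$ that cover an odd closed walk, we can find in polynomial time an independent set of weight at least
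$$\mathrm{LP}(G)-2\sum_i\mathrm{loss}(S_i).$$

*Proof.* Let $\mathcal C=\{\xi\in\mathbb R^V:\xi_u+\xi_v\le0\text{ for all }uv\in E\}$. The all-$\frac12$ point is optimal, so $w\cdot\xi\le0$ on $\mathcal C$.

For $\xi,\eta\in\mathcal C\cap\{0,\pm\frac12\}^V$, let $\xi\circ\eta$ equal $\xi$ on the support of $\xi$ and $\eta$ elsewhere. If an edge has exactly one end $u$ in the support of $\xi$, then $\xi_u=-\frac12$. This shows that $\xi\circ\eta\in\mathcal C$.

For the same reason, $\mathcal C$ contains the vector that equals $\xi+\eta$ on the support of $\xi$ and $0$ elsewhere. That vector is $2\xi+\eta-\xi\circ\eta$. Therefore
$$w\cdot(\xi\circ\eta)\ge2\,w\cdot\xi+w\cdot\eta.\tag{5}$$

For each $i$, extend a half-integral optimum of $G-N[S_i]$ by $1$ on $S_i$ and $0$ on its neighbors. Subtract $\frac12$ from every coordinate to get $\xi^i\in\mathcal C$. Its support contains $N[S_i]$, and $w\cdot\xi^i=-\mathrm{loss}(S_i)$.

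Let $\zeta=\xi^1\circ(\xi^2\circ(\cdots\circ\xi^t))$. By (5), $w\cdot\zeta\ge-2\sum_i\mathrm{loss}(S_i)$. The feasible point $\frac12\mathbf 1+\zeta$ is integral on $\bigcup_iN[S_i]$. By (1), its fractional vertices induce a bipartite graph. Apply (F4). ∎

### Proof of Theorem 1

For an integer $T$, the procedure $\mathrm{Solve}(G,T)$ returns an independent set of weight at least $T$, or reports that none exists. Its *gap* is $\Gamma=\mathrm{LP}(G)-T$, a multiple of $\frac12$.

If $\Gamma<0$, report that no solution exists. Otherwise apply (F2): commit to the vertices of value $1$, subtract their weight from $T$, and delete all integral vertices. This preserves the answer and the gap, and afterwards $\mathrm{LP}(G)=w(V)/2$. If no vertices remain, we are done.

Let $P$ be the convex hull of the incidence vectors of independent sets of weight at least $T$. Run (F3) on $P$, and treat each query $x$ as follows.

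1. If $x\notin\mathrm{FRAC}(G)$ or $w\cdot x<T$, answer with a violated inequality.
2. Otherwise apply Proposition 4. In outcome (a), stop with a solution.
3. In outcome (b), if some core is not independent, answer with its walk inequality.
4. Otherwise, if every core has loss at most $\Gamma/(4K)$, apply Lemma 8. It gives weight at least $\mathrm{LP}(G)-\Gamma=T$, so stop with a solution.
5. Otherwise choose a core $S=S(Q)$ with $\mathrm{loss}(S)>\Gamma/(4K)$, and call $\mathrm{Solve}(G-N[S],\,T-w(S))$. If it returns $I$, stop with the solution $I\cup S$. If it reports that none exists, answer with the walk inequality of $Q$.

**Correctness.** We use induction on the number of vertices. Whenever we answer in step 3 or step 5, no independent set of weight at least $T$ contains the core. Its walk inequality is therefore valid for $P$, and $x$ violates it. So every answer is a correct separation answer.

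If (F3) concludes that $P$ is empty, we report that no solution exists. If it outputs a point of $P$, we treat that point as one more query. No valid inequality is violated, so this query must stop with a solution.

**Running time.** Each call makes polynomially many recursive calls and otherwise takes polynomial time, both in terms of $n+\log W$. The gap of a recursive call is
$$\Gamma-\mathrm{loss}(S)<\Bigl(1-\frac1{4K}\Bigr)\Gamma.$$
Initially $\Gamma\le W$. After $O(\log W)$ levels the gap is below $\frac12$, hence at most $0$. After at most one more level it is negative. Binary search over $T\in\{0,\dots,W\}$ completes the proof. ∎

## 5. Pseudo-disks

We prove Theorem 2 by a parity argument in the style of van Kampen. Equation (6) below is the even-crossing lemma of Buzaglo, Pinchasi and Rote [14].

Suppose the theorem fails. Then there are odd $p,q\ge3$ and pseudo-disks $A_i$ ($i\in\mathbb Z_p$) and $B_j$ ($j\in\mathbb Z_q$) such that, for all $i,j$,
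$$A_i\cap A_{i+1}=\emptyset,\qquad B_j\cap B_{j+1}=\emptyset,\qquad A_i\cap B_j\ne\emptyset.$$
Choose points $a_i\in A_i$, $b_j\in B_j$ and $c_{ij}\in A_i\cap B_j$. Choose paths

- $\alpha_{ij}\subseteq A_i$ from $a_i$ to $c_{ij}$;
- $\beta_{ij}\subseteq B_j$ from $c_{ij}$ to $b_j$;
- $\alpha'_{ij}\subseteq A_i\setminus B_j$ from $c_{i,j-1}$ to $c_{i,j+1}$;
- $\beta'_{ij}\subseteq B_j\setminus A_i$ from $c_{i-1,j}$ to $c_{i+1,j}$.

Perturb the drawing so that the named points are distinct and the paths are polygonal and in general position. By compactness, disjoint paths can be kept disjoint. A dot will denote the number of crossings modulo $2$.

The closed curves $\alpha_{i,j-1}+\alpha_{i,j+1}+\alpha'_{ij}$ and $\beta_{i-1,j}+\beta_{i+1,j}+\beta'_{ij}$ cross an even number of times. The primed part of each avoids the other curve. Thus
$$(\alpha_{i,j-1}+\alpha_{i,j+1})\cdot(\beta_{i-1,j}+\beta_{i+1,j})=0.\tag{6}$$

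Let $\gamma_{ij}=\alpha_{ij}+\beta_{ij}$, a curve from $a_i$ to $b_j$. Let $\nu$ be the sum of $\gamma_{ij}\cdot\gamma_{i'j'}$ over all unordered pairs $\{(i,j),(i',j')\}$ with $i'-i=\pm1$ and $j'-j=\pm1$. In each such pair the two $\alpha$-parts are disjoint, and so are the two $\beta$-parts. Hence $\nu$ is the sum of the left sides of (6) over all $i,j$, and $\nu=0$.

On the other hand, the terms of $\nu$ involving $\gamma_{ij}$ count its crossings with the closed curve formed by the four curves $\gamma_{i\pm1,j\pm1}$. This parity depends only on the ends of $\gamma_{ij}$. So redrawing the curves with the same ends does not change $\nu$.

Apply a piecewise linear homeomorphism that puts the $a_i$ on one line and the $b_j$ on a parallel line. Redraw every $\gamma_{ij}$ as a segment. Each choice of $\{i,i+1\}$ and $\{j,j+1\}$ now contributes exactly one crossing. Thus $\nu\equiv pq\equiv1\pmod2$, a contradiction. ∎

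The Corollary follows from Theorems 1 and 2 and the result of [3] on disks and unit balls.

## 6. Hardness with weights

We prove Theorem 3, using notation local to this section. We first encode $k$-Clique on a grid in the Möbius strip, and then realize that grid by disks.

Assume $k\ge2$. After adding an isolated vertex if necessary, identify $V(H)$ with $\Lambda=\{-L,\dots,L\}$, where $N=2L+1$. Let
$$\Omega=\{Na+b:a,b\in\Lambda\},$$
a symmetric interval of integers. For $X=Na+b$, call $[X]=a$ its *head* and $b$ its *tail*. The head is an odd, nondecreasing function of $X$.

A function $g$ of two integer variables is *submodular* if $g(X+1,Y)-g(X,Y)$ is nonincreasing in $Y$. Examples are $-XY$ and $|X-Y|$. Submodularity is preserved by sums, by exchanging the arguments, by negating both arguments, and by applying a nondecreasing map to either argument.

### 6.1 Möbius systems

A *system* has a height $h$ and an odd length $m$. Its cells are the pairs $(i,j)$ with row $i\in\{-\frac{h-1}2,\dots,\frac{h-1}2\}$ and column $j\in\mathbb Z$. An *assignment* gives each cell a value in $\Omega$, subject to
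$$X_{-i,j+m}=-X_{i,j}.\tag{7}$$

*Gap $j$* lies between columns $j$ and $j+1$. Constraints and costs are placed on grid edges in columns and gaps $0,\dots,m-1$, as follows.

- Any edge may be a *tie*, which requires equal heads at its ends.
- A vertical edge may instead be a *strong tie*, which requires equal values, or may carry an integer submodular cost.

The *magnitude* $M$ is the sum of the maximum absolute values of the costs. A system with $t$ marked cells *encodes* $f:\Lambda^t\to\mathbb Z$ if, for every $a\in\Lambda^t$, $f(a)$ is the least cost of an assignment that respects all ties and has heads $a$ at the marked cells.

**Lemma 9.** Given a system encoding $f$ and functions $\phi_1,\dots,\phi_t:\Lambda^2\to\{0,1\}$, we can construct in polynomial time a system encoding
$$(a,d)\mapsto f(a)+\sum_{i=1}^t\phi_i(a_i,d).$$
It has height $4h+2$, length $5m$, and magnitude at most $(M+1)(hmN)^{O(1)}$.

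*Proof.* **Layout.** Replace each old cell by four vertically consecutive copies joined by strong ties. Put the old vertical constraints and costs between consecutive groups of copies.

Insert four columns in each old gap. Between horizontally adjacent old cells $u,v$, use the following block.

```
u | p  p  p  d | v
u | .  d  z  d | v
u | .  d  q  q | v
u | .  d  d  d | v
```

Dots are unused cells. Within the block, add ties

- between adjacent cells with the same letter;
- between the leftmost `p` and `u`, and between the rightmost `q` and `v`;
- between `z` and its left and right neighbors.

Also tie the bottom right `d` of each block to the top right `d` of the block below. The `p` cells then have head $[u]$ and the `q` cells have head $[v]$. All `d` and `z` cells in old gap $j$ have a common head $d_j$.

Add a top row and a bottom row, each tied along its whole length. Mark a top cell and call its head $d$. By (7), the bottom row has head $-d$.

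For even $j$, tie the uppermost `d` of gap $j$ to the top row. For odd $j$, tie a lowermost `d` to the bottom row. Thus $d_j=(-1)^jd$ for $0\le j<m$.

**Arbitrary interactions with $d$.** Each block has an untied vertical `p`–`d` edge and an untied vertical `q`–`d` edge. So every old cell $u$ has one available vertical edge with heads $([u],d)$ and another with heads $([u],-d)$.

For $u$ in column $0$, the second edge is next to its image in column $m$. Since $m-1$ is even, the heads there are $(-[u],d)$. This is equivalent after negating both arguments.

We can therefore add any integer function $g([u],d)$ to the total cost. With $J=4\max|g|$, put
$$g([u],d)-J[u]d\qquad\text{and}\qquad -J[u]\cdot(-d)$$
on these two edges. Each is submodular in the heads of its edge, and their sum is $g$. Use this to add all the terms $\phi_i(a_i,d)$.

**Restoring the old horizontal ties.** Let $B=2M+1$. Suppose that $u,v$ were tied across gap $j$. Write the value of their cell `z` as $Z=Na+b$. On each of the two vertical edges at `z`, put the cost
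$$B|y-b|-2Bya,$$
where $y$ is the head at the other end.

The increment of this cost in $y$ is $\pm B-2Ba$, with the plus sign exactly when $b\le y$. This is nonincreasing in $Z$, so the cost is submodular.

The ties force $a=d_j$. By the preceding step, we can add $2B[u]d_j$ and $2B[v]d_j$ to cancel the product terms. What remains is
$$B\,|[u]-b|+B\,|[v]-b|.$$
The tail $b$ is otherwise unconstrained, and minimizing over it gives $B\,|[u]-[v]|$.

Every old assignment respecting the vertical constraints extends to the new system, for every $d$. Since $B>2M$, violating an old horizontal tie is never optimal for given marked heads. So the new system encodes the required function. The size bounds follow directly from the construction. ∎

Start with the unconstrained system with $h=1$, $m=5$ and no marked cells. Apply Lemma 9 $k$ times, to encode the number of pairs $i<j$ with $a_ia_j\notin E(H)$. Then $h,m=2^{O(k)}$ and $\log(M+1)=O(k^2+k\log N)$.

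Finally, replace ties and strong ties by the costs $(2M+1)|[X]-[Y]|$ and $(2M+1)|X-Y|$, respectively. This does not change the minimum. We obtain a sum of submodular edge costs whose minimum, subject only to (7), is zero if $H$ has a $k$-clique and positive otherwise.

### 6.2 Weighted clauses

We use the standard threshold expansion of submodular functions (see [15]). If $g$ is submodular, then $-g$ is a sum of unary functions and a nonnegative integer combination of indicators of events "$X\ge\alpha$ and $Y\ge\beta$". The coefficients are the mixed second differences of $-g$. Each unary function is a constant plus a nonnegative integer combination of indicators of upper and lower bounds.

Substitute $Y_{i,j}=(-1)^jX_{(-1)^ji,\,j}$. Since $m$ is odd, (7) becomes $Y_{i,j+m}=Y_{i,j}$. Vertical costs are now submodular in $(Y_{i,j},Y_{i+1,j})$, and horizontal costs are submodular in $(-Y_{-i,j-1},Y_{i,j})$.

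Up to a known constant, the negative of the total cost is therefore the weight of the satisfied clauses in a positively weighted list. The clauses have two types:

- **(H)** $Y_{i,j}\ge\alpha$ and $Y_{-i,j-1}\le\beta$;
- **(V)** $Y_{i,j}\ge\alpha$ and $Y_{i+1,j}\ge\beta$.

Here $\alpha,\beta\in\Omega$, and $j\in\mathbb Z_m$ is the *layer* of the clause. Unary terms are clauses of type (H) with one vacuous bound.

Add $2^kN$ entirely vacuous clauses of weight one. The list then has $n=2^{O(k)}N^{O(1)}$ clauses, with weights of $O(\log^2n)$ bits. For a known $T$, satisfied weight at least $T$ is attainable exactly when $H$ has a $k$-clique.

Two clauses *conflict* if one gives a lower bound on a variable that exceeds the other's upper bound on it. A set of clauses is simultaneously satisfiable exactly when no two conflict. Conflicts occur only between consecutive layers.

Let $\eta=1/(10N^2)$. Assign numbers $(s,r,\ell)$ to each clause:
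$$
\begin{array}{llll}
\text{(H)}&s=i,&r=\eta\alpha,&\ell=-\eta(\beta+\tfrac12);\\[2pt]
\text{(V)}&s=i+\tfrac12+\tfrac\eta2(\beta-\alpha),&r=\eta\alpha+(s-i)^2,&\ell=-1.
\end{array}
$$
Always $r<\frac12$ and $\ell\le\frac1{20}$. If the clause imposes $Y_{t,j}\ge\gamma$, then $r-(s-t)^2=\eta\gamma$. For every other row $t$, we have $|s-t|\ge1$.

For a clause in layer $j$ and a primed clause in layer $j+1$, put
$$\sigma=r+\ell'-(s+s')^2.$$
If they impose $Y_{t,j}\ge\gamma$ and $Y_{t,j}\le\beta'$ on a common variable, then $s'=-t$ and $\sigma=\eta(\gamma-\beta'-\frac12)$. In every other case $\sigma<-\frac14$. Hence
$$|\sigma|\ge\eta/2,\qquad\text{and the two clauses conflict exactly when }\sigma>0.\tag{8}$$

### 6.3 Disks and unit balls

Let $\theta=\pi-\pi/m$, $R=1/\sin(\theta/2)$, and $c_j=R(\cos j\theta,\sin j\theta)$ for $j\in\mathbb Z_m$. These points are the vertices of a regular $m$-gon. The vectors $n_j=c_{j+1}-c_j$ are its longest diagonals and have length $2$. All other distances are at most $2-\Omega(m^{-2})$.

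The vectors $n_{j-1}$ and $n_j$ are linearly independent. For a clause in layer $j$, define $\tau\in\mathbb R^2$ by
$$2\langle n_j,\tau\rangle=2s^2-r,\qquad 2\langle n_{j-1},\tau\rangle=\ell-2s^2.$$
Represent the clause by a disk of the same weight, with radius and center
$$\varrho=1+\frac{\varepsilon s}{\sqrt{R^2-1}},\qquad o=\varrho c_j+\varepsilon^2\tau.$$

For clauses in layers $j$ and $j+1$, the identity $\|\varrho'c_{j+1}-\varrho c_j\|^2=R^2(\varrho-\varrho')^2+4\varrho\varrho'$ gives
$$
\begin{aligned}
\|o'-o\|^2-(\varrho+\varrho')^2
&=\varepsilon^2\bigl((s-s')^2+2\langle n_j,\tau'-\tau\rangle\bigr)+O(\varepsilon^3)\\
&=\varepsilon^2\sigma+O(\varepsilon^3).
\end{aligned}\tag{9}
$$
The implied factor is polynomial in $h$ and $m$.

Choose $\varepsilon$ to be a sufficiently small inverse polynomial in $hmN$. By (8) and (9), disks in consecutive layers are disjoint exactly when their clauses conflict. Disks in the same layer or in nonconsecutive layers intersect. All these inequalities have inverse polynomial margins, so centers and radii can be rounded to rationals of $O(\log(hmN))$ bits.

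The cliques of the disk graph are thus exactly the simultaneously satisfiable sets of clauses. This proves Theorem 3 for disks.

For unit balls, use the centers $o=(c_j+\varepsilon^2\tau,\ \varepsilon s)\in\mathbb R^3$. In consecutive layers, $\|o'-o\|^2-4=\varepsilon^2\sigma+O(\varepsilon^4)$, and the same argument applies. ∎

## References

1. V. E. Brimkov, K. Junosza-Szaniawski, S. Kafer, J. Kratochvíl, M. Pergel, P. Rzążewski, M. Szczepankiewicz, J. Terhaar. Homothetic polygons and beyond: intersection graphs, recognition, and maximum clique. arXiv:1411.2928.
2. B. N. Clark, C. J. Colbourn, D. S. Johnson. Unit disk graphs. *Discrete Math.* 86 (1990).
3. M. Bonamy, É. Bonnet, N. Bousquet, P. Charbit, P. Giannopoulos, E. J. Kim, P. Rzążewski, F. Sikora, S. Thomassé. EPTAS and subexponential algorithm for Maximum Clique on disk and unit ball graphs. *J. ACM* 68(2) (2021).
4. É. Bonnet, N. Grelier, T. Miltzow. Maximum clique in disk-like intersection graphs. FSTTCS 2020; arXiv:2003.02583.
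5. N. Grelier. Computing a maximum clique in geometric superclasses of disk graphs. arXiv:2007.03492.
6. J. M. Keil, D. Mondal. The maximum clique problem in a disk graph made easy. SoCG 2025.
7. J. Gao, P. Gawrychowski, P. Giannopoulos, W. Mulzer, S. Singh, F. Staals, M. Zehavi. Near-linear and parameterized approximations for maximum cliques in disk graphs. SWAT 2026.
8. Z. Dvořák, J. Pekárek. Induced odd cycle packing number, independent sets, and chromatic number. arXiv:2001.02411.
9. G. L. Nemhauser, L. E. Trotter. Vertex packings: structural properties and algorithms. *Math. Programming* 8 (1975).
10. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
11. D. Lokshtanov, N. S. Narayanaswamy, V. Raman, M. S. Ramanujan, S. Saurabh. Faster parameterized algorithms using linear programming. *ACM Trans. Algorithms* 11 (2014).
12. R. D. Carr, L. K. Fleischer, V. J. Leung, C. A. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.
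13. V. Guruswami, A. K. Sinop. Faster SDP hierarchy solvers for local rounding algorithms. FOCS 2012.
14. S. Buzaglo, R. Pinchasi, G. Rote. Topological hypergraphs. In *Thirty Essays on Geometric Graph Theory*, Springer, 2013.
15. D. Cohen, M. Cooper, P. Jeavons, A. Krokhin. A maximal tractable class of soft constraints. *J. Artificial Intelligence Res.* 22 (2004).
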